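# Noetherian subgroups of the Nottingham group

Claude

*Autonomous unpublished manuscript*

## Introduction

The Nottingham group $J$ is the pro-$p$-group of those automorphisms of the field $\mathbb F_p((t))$ which fix $t$ modulo $t^2$. The depth of an element $g\neq 1$ is the integer $n$ for which $g(t)=t+at^{n+1}+\ldots$ with $a\ne 0$. By a theorem of Camina ([Cam]) every countably based pro-$p$-group is isomorphic to a closed subgroup of $J$, so no finiteness property holds for such subgroups in general. In [Fes] Fesenko singled out the subgroups
$$T[q]:=\Big\{\,t\mapsto t+\sum_{i\ge1}a_it^{qi+1}\Big\},$$
where $q>1$ is a power of $p$. For odd $p$ he showed that they are torsionfree and hereditarily just infinite, and Griffin ([Gri]) showed that they have finite width. About their closed subgroups of infinite index little seems to be known beyond explicit examples, such as the index subgroups of [BK]. We know of no published result which decides whether $T[q]$ contains a nonabelian free pro-$p$-group, or an abelian group of infinite rank. In this paper we settle these questions by a finiteness theorem which covers all closed subgroups of $T[q]$.

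Our approach rests on the principle, familiar from Lazard's work [Laz], that a complete filtered group inherits finiteness properties from its associated graded object. For a closed subgroup $H\subseteq J$ this object amounts to the set $S(H)$ of depths of its elements. The graded Lie algebra of $T[q]$ is abelian, so its bracket is of no use. Instead we fix one element $x\in H$ whose depth $c$ is divisible by $p$. In a suitable basis, commutation with $x$ moves the index $p^ai$, with $i$ prime to $p$, to $p^a(i+c)$. This map does not preserve the order of the indices, so the leading term of a commutator need not come from the leading term of the original element. We show that, for elements in a normal form, any other source has a smaller exponent $a$. An induction on $a$ then proves that $S(H)$ is eventually periodic in $i$, uniformly in $a$.

Our first main result is that *every closed subgroup of $J$ which contains an element of depth divisible by $p$ is finitely generated*. In particular each $T[q]$ is noetherian, meaning that it satisfies the ascending chain condition on closed subgroups. It therefore contains neither a nonabelian free pro-$p$-group nor an abelian group of infinite rank. Lubotzky and Mann raised the question whether a noetherian pro-$p$-group has to be $p$-adic analytic ([LM]; see also the problem list in [NH]). Fesenko's groups thus turn out to be explicit counterexamples, and for odd $p$ they have finite width.

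Our second main result concerns dimension. A closed subgroup as above has rational Hausdorff dimension, and this dimension is zero exactly when the subgroup is $p$-adic analytic. For a closed subgroup of $T[q]$ we show in addition that every proper quotient is $p$-adic analytic.

The basis which we use is a special case of the one in Sen's study of a single wild automorphism ([Sen]). Commutator calculations which follow depths along arithmetic progressions already appear in [Fes] and [Gri]. Our results concern subgroups only. They do not decide whether a pro-$p$-group with noetherian completed group algebra is $p$-adic analytic.

Section 1 collects the elementary properties of depth. In section 2 we put an element of depth divisible by $p$ into a standard form and construct the basis. The periodicity of $S(H)$ is proved in section 3, and the two main results follow in sections 4 and 5.

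**Notation:** Throughout, $p$ is an arbitrary prime, $R:=\mathbb F_p[[t]]$ and $F:=\mathbb F_p((t))$. We write $\operatorname{ord}$ for the $t$-adic valuation and $D$ for the derivation $t\,d/dt$. Any integer $n\ge1$ is written as $n=p^{v(n)}n'$ with $n'$ prime to $p$. The product in $J$ is composition of automorphisms, and $[g,h]:=ghg^{-1}h^{-1}$.

Generation always means topological generation. The rank of a pro-$p$-group is the supremum of the minimal numbers of generators of its closed subgroups. A pro-$p$-group is $p$-adic analytic if and only if its rank is finite ([DDMS] Chap. 8).

## 1. Depth sets

For $g\in J$ we define $\ell(g)\in tR$ by
$$g(t)=t\,(1+\ell(g)).$$
The map $\ell:J\to tR$ is a homeomorphism, and the depth of $g\ne1$ is $d(g):=\operatorname{ord}\ell(g)$. Whenever we speak of the depth of an element, that element is understood to be nontrivial. The subset $J_n:=\ell^{-1}(t^nR)$ is the kernel of the action of $J$ on $R/t^{n+1}R$, and hence is an open normal subgroup. In particular, conjugation preserves depth.

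From the definition we have
$$1+\ell(gh)=(1+\ell(g))\,\big(1+g(\ell(h))\big).\tag{1}$$
Let $h\in J_n$. Expanding $h(t^m)=t^m(1+\ell(h))^m$ gives, for any nonzero $f\in R$,
$$h(f)\equiv f+\ell(h)\,Df \pmod{t^{2n+\operatorname{ord}f}}.\tag{2}$$
Taking $n=d(h)$ we obtain
$$\operatorname{ord}\big((h-1)f\big)=\operatorname{ord}f+d(h)\qquad\text{if } p\nmid\operatorname{ord}f.\tag{3}$$
Every continuous derivation of $F$ is an $F$-multiple of $D$. For $g\in J$ we may therefore write $gDg^{-1}=\kappa(g)D$, where $\kappa(g)\in1+tR$.

**Lemma 1.1:** *Let $g\in J$ and $h\in J_n$; we then have:*

*i. $\ell(gh)\equiv\ell(g)+\ell(h)\pmod{t^{n+1}}$;*

*ii. $\ell$ induces an isomorphism of groups $J_n/J_{2n}\cong t^nR/t^{2n}R$;*

*iii. $\ell(ghg^{-1})\equiv\kappa(g)\,g(\ell(h))\pmod{t^{2n}}$;*

*iv. if $p$ divides $d(g)$ then $d(g^p)=p\,d(g)$.*

Proof: By (1) we have
$$\ell(gh)-\ell(g)-\ell(h)=(g-1)\ell(h)+\ell(g)\,g(\ell(h)).$$
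If $g\in J_m$ then the right hand side lies in $t^{n+m}R$. The cases $m=1$ and $m=n$ give i. and ii.

For iii. we use (2) with $f=g^{-1}(t)$ and then apply $g$. This gives
$$ghg^{-1}(t)\equiv t+g(\ell(h))\,\kappa(g)\,t\pmod{t^{2n+1}}.$$

For iv. note that $g^p-1=(g-1)^p$ as linear operators on $R$. Each of the integers $1+j\,d(g)$ is prime to $p$. Applying (3) $p$ times therefore shows that $(g-1)^pt$ has order $1+p\,d(g)$. ∎

**Definition:** *The depth set of a closed subgroup $H\subseteq J$ is $S(H):=\{d(h):1\ne h\in H\}$.*

If $n\in S(H)$ then, by taking powers, we find elements $h\in H\cap J_n$ for which $\ell(h)$ has any prescribed value in $t^nR/t^{n+1}R$.

**Lemma 1.2:** *If $K\subseteq H$ are closed subgroups of $J$ with $S(K)=S(H)$ then $K=H$.*

Proof: Let $h\in H$ have depth $n$. By Lemma 1.1.i there is a $k\in K$ with $hk\in J_{n+1}$. Repeating this step we see that $H\subseteq KJ_m$ for every $m$. Since $K$ is closed the assertion follows. ∎

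Suppose that we are given, for each $m\ge1$, an element $e_m\in R$ of order $m$. Then every element of $tR$ has a unique expansion $\sum_m a_me_m$ with $a_m\in\mathbb F_p$.

**Lemma 1.3:** *Let $H\subseteq J$ be a closed subgroup; for any $n\in S(H)$ there is an $h\in H$ such that*
$$\ell(h)=e_n+\sum_{m>n,\ m\notin S(H)}a_me_m .$$

Proof: We start with an element $h\in H$ such that $\ell(h)\equiv e_n \pmod{t^{n+1}}$, and we go through the integers $m>n$ in $S(H)$ in increasing order. At the step $m$ we multiply on the right by an element of $H\cap J_m$. By Lemma 1.1.i this leaves the coefficients of $e_1,\ldots,e_{m-1}$ unchanged, and a suitable choice makes the coefficient of $e_m$ zero. The resulting sequence converges in $H$, and its limit has the required form. ∎

We call a subset $A\subseteq\mathbb N_0$ *saturated* if $a\in A$ and $a\ge1$ imply $a+1\in A$. Such a set is determined by whether it contains $0$ and by its least positive element, if there is one. This has two consequences:

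– Any saturated set is the smallest saturated set containing some subset of at most two of its elements.

– Any ascending chain of saturated sets becomes stationary.

For a closed subgroup $H\subseteq J$ and an integer $i\geq1$ prime to $p$ we put
$$A_i(H):=\{a\in\mathbb N_0: p^ai\in S(H)\}.$$
By Lemma 1.1.iv this set is saturated. From now on the letter $i$ always denotes a positive integer prime to $p$.

**Lemma 1.4:** *Let $K\subseteq H$ be closed subgroups of $J$ and let $b\geq1$ be an integer such that $A_i(K)=A_i(H)$ for all $i>b$; then $H$ is generated by $K$ together with at most $2b$ further elements.*

Proof: For each $i\le b$ choose at most two elements of $A_i(H)$ which lie in no smaller saturated set. For each such element $a$ choose an element of $H$ of depth $p^ai$. The closed subgroup generated by these elements and $K$ has the same depth set as $H$, so Lemma 1.2 applies. ∎

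## 2. Automorphisms of depth divisible by $p$

We put $T:=T[p]$. An element $g\in J$ commutes with $D$ if and only if $D(g(t))=g(t)$, and this is equivalent to $\ell(g)\in\mathbb F_p[[t^p]]$. Hence
$$T=\{g\in J: gD=Dg\}=\{g\in J:\kappa(g)=1\}.$$
In particular $T$ is a closed subgroup of $J$. Its depth set is $p\mathbb N$, and it contains each $T[q]$.

**Proposition 2.1:** *Any $x\in J$ whose depth is divisible by $p$ is conjugate in $J$ to an element of $T$.*

Proof: *Step 1:* We construct a derivation which commutes with $x$. Put $c:=d(x)$, let $k\ge0$, and put $N:=p^kc$. By Lemma 1.1.iv the element $x^{p^k}$ has depth $N$. So $x$ has infinite order, and
$$\ell(x^{p^k})=\alpha_kt^Nw_k\qquad\text{with }\alpha_k\in\mathbb F_p^\times,\ w_k\in1+tR.$$
Since $x$ commutes with $x^{p^k}$, Lemma 1.1.iii gives
$$\kappa(x)\,x(t^N)\,x(w_k)\equiv t^Nw_k\pmod{t^{2N}}.$$
On the other hand $x(t^N)=t^N(1+\ell(x)^{p^k})^c\equiv t^N\pmod{t^{2N}}$. It follows that
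$$\kappa(x)\,x(w_k)\equiv w_k\pmod{t^{N}}.$$
Let $w$ be the limit of a convergent subsequence of $(w_k)_k$ in the compact set $1+tR$. Then $\kappa(x)x(w)=w$, which says that $D_1:=wD$ commutes with $x$.

*Step 2:* We show that $D_1^p=D_1$. The fixed field of $x$ is $\mathbb F_p$. For otherwise it would contain a nonzero element $y$ of positive order, and hence the subfield $\mathbb F_p((y))$. Since $F$ is finite over this subfield, $x$ would have finite order.

Now $D_1^p$ is a continuous derivation, so $D_1^p=fD_1$ for some $f\in F$. Both derivations commute with $x$, and therefore $f\in\mathbb F_p$. Both act as the identity on $tR/t^2R$, and therefore $f=1$.

*Step 3:* Put $s:=t-(D_1-1)^{p-1}t$. Since $D_1-1$ maps $tR$ into $t^2R$ we have $s\equiv t\pmod{t^2}$. By Step 2 we have $(D_1-1)^p=D_1-1$, and hence $D_1s=s$. Let $g\in J$ be the element with $g(t)=s$. The continuous derivations $gDg^{-1}$ and $D_1$ agree on the uniformizer $s$, so they are equal. It follows that $g^{-1}xg$ commutes with $D$. ∎

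Fix an element $x\in T$ of depth $c$. For $n\ge1$ we put
$$n^+:=n+p^{v(n)}c=p^{v(n)}(n'+c).$$
Because $p$ divides $c$ we have $v(n^+)=v(n)$ and $(n^+)'=n'+c$. In particular the map $n\mapsto n^+$ is injective.

**Lemma 2.2** (compare [Sen])**:** *There are elements $e_n\in R$, for $n\ge1$, such that $\operatorname{ord}e_n=n$ and $(x-1)e_n=e_{n^+}$.*

Proof: For $i<c$ put $e_i:=t^i$, and define inductively $e_{i+c}:=(x-1)e_i$. By (3) each $e_i$ has order $i$. Then put $e_{p^ai}:=e_i^{p^a}$. The asserted formula holds for these elements as well, since $x-1$ commutes with the $p$-th power map of $R$. ∎

For a nonzero $f=\sum_ma_me_m$ the injectivity of $m\mapsto m^+$ now gives
$$\operatorname{ord}\big((x-1)f\big)=\min\{m^+:a_m\neq0\}.\tag{4}$$
Moreover $\kappa(x)=1$, so Lemma 1.1.ii and iii give
$$\ell([x,h])\equiv(x-1)\,\ell(h)\pmod{t^{2n}}\qquad\text{for any }h\in J_n.\tag{5}$$

## 3. Periodicity of depth sets

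In this section $H\subseteq J$ is a closed subgroup and $x\in H$ is an element whose depth $c$ is divisible by $p$. We keep the notation $n^+=p^{v(n)}(n'+c)$.

**Lemma 3.1:** *Let $n\in S(H)$ with $n'>c$; there is an $h\in H$ of depth $n$ such that $d([x,h])=m^+$, where either $m=n$ or*
$$m\notin S(H),\qquad v(m)<v(n),\qquad\text{and}\qquad m'>n'.$$

Proof: The assertion is invariant under conjugation, so by Prop. 2.1 we may assume that $x\in T$. We take the elements $e_m$ from Lemma 2.2 and choose $h$ as in Lemma 1.3. Among the indices which occur in the expansion of $\ell(h)$, let $m$ be the one for which $m^+$ is smallest. Since $n$ occurs and $n'>c$ we have
$$m^+\le n^+<2n.$$
Hence (4) and (5) show that $d([x,h])=m^+$.

Suppose that $m\ne n$. By the choice of $h$ we then have $m>n$ and $m\notin S(H)$. The inequality $m+p^{v(m)}c\le n+p^{v(n)}c$ forces $v(m)<v(n)$. Together with $m>n$ this gives $m'>n'$. ∎

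Let $C$ denote the finite set of those residue classes modulo $c$ which are prime to $p$. We write $\bar\imath\in C$ for the class of $i$. For $r\in C$ we define
$$B_r(H):=\{a\in\mathbb N_0: a\in A_i(H)\text{ for all sufficiently large } i\in r\}.$$
This set is again saturated.

**Definition:** *An integer $b\ge c$ is called a threshold for $H$ if $B_{\bar\imath}(H)\subseteq A_i(H)$ for all $i>b$.*

A threshold always exists. Indeed, since $A_i(H)$ is saturated, the inclusion has to be checked only for at most two elements of each of the finitely many sets $B_r(H)$. The next result says that the opposite inclusion holds beyond the same bound.

**Proposition 3.2:** *Let $b$ be a threshold for $H$; we then have:*

*i. $A_i(H)=B_{\bar\imath}(H)$ for all $i>b$;*

*ii. for any $n\in S(H)$ with $n'>b$ there is an $h\in H$ such that $d([x,h])=n^+$.*

Proof: We prove the following statement by induction on $a$.

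$(\ast)$ If $n=p^ai\in S(H)$ with $i>b$, then ii. holds for $n$ and $a\in B_{\bar\imath}(H)$.

Assume that $(\ast)$ holds for all exponents smaller than $a$. Let $n=p^ai\in S(H)$ with $i>b$, and let $h$ and $m$ be as in Lemma 3.1.

Suppose that $m\neq n$. Then $m\notin S(H)$, $v(m)<a$ and $m'>b$. Let $r\in C$ be the class of $m'$. Since $[x,h]\in H$, the integer $m^+=p^{v(m)}(m'+c)$ lies in $S(H)$. The induction hypothesis applies to it and gives $v(m)\in B_r(H)$. But $b$ is a threshold and $m'>b$, so $v(m)\in A_{m'}(H)$. This says that $m\in S(H)$, a contradiction.

Hence $m=n$. So ii. holds for $n$, and $n^+=p^a(i+c)$ lies in $S(H)$. The same argument now applies to $n^+$. Repeating it we find that $p^a(i+jc)\in S(H)$ for all $j\ge0$, which means that $a\in B_{\bar\imath}(H)$. This proves $(\ast)$, and both assertions follow. ∎

## 4. The ascending chain condition

**Theorem 4.1:** *Let $x\in J$ be an element whose depth is divisible by $p$; then the closed subgroups of $J$ which contain $x$ satisfy the ascending chain condition, and each of them is finitely generated.*

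Proof: Let $H_1\subseteq H_2\subseteq\ldots$ be closed subgroups containing $x$. For each of the finitely many $r\in C$ the saturated sets $B_r(H_k)$ increase with $k$. After dropping finitely many terms of the chain we may assume that they are independent of $k$.

Let $b$ be a threshold for $H_1$. For any $k$ and any $i>b$ we have
$$B_{\bar\imath}(H_k)=B_{\bar\imath}(H_1)\subseteq A_i(H_1)\subseteq A_i(H_k).$$
So $b$ is a threshold for every $H_k$. By Prop. 3.2.i the sets $A_i(H_k)$ with $i>b$ are independent of $k$. For each of the finitely many $i\le b$ the chain of saturated sets $A_i(H_k)$ becomes stationary. Hence $S(H_k)$ is independent of $k$ for large $k$, and by Lemma 1.2 so is $H_k$.

Suppose that a closed subgroup $H$ containing $x$ were not finitely generated. Starting from $x$ and adjoining one element of $H$ at a time, we would obtain a strictly increasing chain of closed subgroups containing $x$. ∎

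**Corollary 4.2:** *For every prime $p$ and every power $q>1$ of $p$, the group $T[q]$ is a torsionfree noetherian pro-$p$-group which is not $p$-adic analytic.*

Proof: Every nontrivial element of $T[q]$ has depth divisible by $p$. So $T[q]$ is torsionfree by Lemma 1.1.iv. An ascending chain of closed subgroups either consists of trivial groups or eventually contains a fixed nontrivial element, and in the latter case Thm. 4.1 applies.

By Lemma 1.1.ii the section $(T[q]\cap J_{qm})/(T[q]\cap J_{2qm})$ is elementary abelian of rank $m$, for every $m\ge1$. Hence $T[q]$ has infinite rank. ∎

**Corollary 4.3:** *No quotient of a closed subgroup of $T[q]$ is a nonabelian free pro-$p$-group, an abelian group of infinite rank, or the pro-$p$ wreath product $\mathbb F_p[[\mathbb Z_p]]\rtimes\mathbb Z_p$.*

Proof: The noetherian property passes to closed subgroups and to quotients. An abelian pro-$p$-group of infinite rank is not finitely generated. The wreath product contains such a group, and it is a quotient of every nonabelian free pro-$p$-group. ∎

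By Camina's theorem $J$ has closed subgroups which are not finitely generated. So the hypothesis on the depth of $x$ in Thm. 4.1 cannot be omitted.

## 5. Dimension theory for closed subgroups

We give $J$ the invariant metric in which $J_n$ has diameter $[J:J_n]^{-1}$. According to [BS] Thm. 2.4 the Hausdorff dimension of a closed subgroup $H$ is the lower limit of $\log[HJ_n:J_n]/\log[J:J_n]$. Since each $J_n/J_{n+1}$ has order $p$, this says that
$$\dim H=\liminf_{N\to\infty}\frac{\#\{n\in S(H):n\le N\}}{N}.$$

**Theorem 5.1:** *Let $H\subseteq J$ be a closed subgroup which contains an element whose depth $c$ is divisible by $p$; we then have:*

*i. The above lower limit is a limit, and*
$$\dim H=\frac1c\sum_{r\in C}\ \sum_{a\in B_r(H)}p^{-a}$$
*is a rational number;*

*ii. $\dim H=0$ if and only if $H$ is $p$-adic analytic.*

Proof: Let $b$ be a threshold for $H$.

i. Fix $a\ge0$. By Prop. 3.2.i the set $\{n\in S(H):v(n)=a\}$ differs only by a finite set from the disjoint union of the progressions $\{p^ai:i\in r\}$, taken over those $r\in C$ with $a\in B_r(H)$. Each of these progressions has density $1/(p^ac)$. The integers with $v(n)\ge a_0$ have density $p^{-a_0}$, which tends to zero as $a_0$ grows. Hence $S(H)$ has a density, and it is given by the asserted formula. The inner sums are rational because the sets $B_r(H)$ are saturated.

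ii. Suppose that $\dim H=0$. Then all $B_r(H)$ are empty, so $A_i(H)$ is empty for $i>b$. The same then holds for every closed subgroup of $H$. Lemma 1.4 with $K=1$ shows that $H$ has rank at most $2b$.

Suppose that $\dim H>0$. By Lemma 1.1.ii the section $(H\cap J_N)/(H\cap J_{2N})$ is elementary abelian, and its rank is the number of $n\in S(H)$ with $N\le n<2N$. By i. this number is asymptotic to $N\dim H$. So $H$ has infinite rank. ∎

For example $\dim T[q]=1/q$. Hence $T[p]\supset T[p^2]\supset\ldots$ is an infinite descending chain of nonanalytic noetherian groups, each of infinite index in the preceding one.

**Theorem 5.2:** *Let $H\subseteq J$ be a closed subgroup and let $K$ be a closed normal subgroup of $H$ which contains an element of depth divisible by $p$; then $\dim K=\dim H$, and $H/K$ is $p$-adic analytic.*

Proof: Let $x\in K$ have depth $c$ divisible by $p$, and let $b$ be a threshold for $H$. Consider any $p^ai\in S(H)$ with $i>b+c$. By Prop. 3.2.i the integer $n:=p^a(i-c)$ lies in $S(H)$ as well. By Prop. 3.2.ii there is an $h\in H$ such that $[x,h]$ has depth $n^+=p^ai$. This commutator lies in $K$. We conclude that
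$$A_i(K)=A_i(H)\qquad\text{for all } i>b+c.$$
Hence $B_r(K)=B_r(H)$ for all $r$, and the dimensions agree by Thm. 5.1.i.

Any closed subgroup between $K$ and $H$ has the same sets $A_i$ for $i>b+c$. By Lemma 1.4 it is generated by $K$ and at most $2(b+c)$ further elements. So $H/K$ has rank at most $2(b+c)$. ∎

**Corollary 5.3:** *Every closed subgroup $H$ of $T[q]$ is finitely generated and has rational Hausdorff dimension. Either $H$ is $p$-adic analytic and $\dim H=0$, or $H$ has infinite rank and $\dim H>0$. In both cases the quotient of $H$ by any nontrivial closed normal subgroup is $p$-adic analytic.*

Proof: Every nontrivial closed subgroup of $T[q]$ contains an element of depth divisible by $p$. So Thm. 4.1, Thm. 5.1 and Thm. 5.2 apply. ∎
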